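\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}

\renewcommand{\phi}{\varphi}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\Z{\mathbb Z}
\def\E{\mathcal E}
\def\X{\mathcal X}
\def\Y{\mathcal Y}
\def\D{\mathcal D}
\def\PP{\mathcal P}
\def\LL{\mathcal L}
\def\OO{\mathcal O}
\def\Ot{\widetilde O}
\def\eps{\epsilon}
\def\la{\lessapprox}
\def\ga{\gtrapprox}
\def\ov{\overline}
\def\per{\mathrm{per}}
\def\dist{\operatorname{dist}}

\begin{document}

\title[Unbounded orbits for the LLL equation]{Unbounded Sobolev Orbits for the Cubic Lowest Landau Level Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

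\begin{abstract}
We prove that the cubic lowest Landau level equation has unbounded orbits in Sobolev spaces. For every large $s$, we construct a solution whose Sobolev norm of order $s$ exceeds a positive power of $t$ at all large times. We also construct solutions in the Schwartz class whose high Sobolev norms grow faster than any prescribed subpolynomial function. The same statements follow for the continuous resonant equation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The cubic lowest Landau level equation}
Let $\E$ be the space of functions $u\in L^2(\C)$ such that $e^{|z|^2/2}u(z)$ is entire, and let $\Pi$ be the orthogonal projection onto $\E$. We study
\begin{equation}\label{LLL}\tag{LLL}
i\partial_tu=\Pi(|u|^2u),\qquad u(0)=u_0\in\E .
\end{equation}
This equation models rapidly rotating Bose--Einstein condensates \cite{ABN,Nier}. Up to a constant factor, it is also the restriction to $\E$ of the continuous resonant equation (CR) of \cite{FGH}, which is the resonant system of the cubic Schr\"odinger equation with harmonic potential on $\R^2$, see \cite{GHT}.

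Set $\|u\|_{L^{2,s}}=\|\langle z\rangle^su\|_{L^2}$ and $L^{2,s}_\E=L^{2,s}\cap\E$. On $\E$ this norm is equivalent to the harmonic Sobolev norm $\|(-\Delta+|z|^2)^{s/2}u\|_{L^2}$, by \cite[Lemma C.1]{GGT}. The equation is globally well-posed in $L^{2,s}_\E$ for every $s\ge0$, see \cite{Nier,GGT}. It conserves the integrals of $|u|^2$, $z|u|^2$ and $|z|^2|u|^2$, so that orbits are bounded in $L^{2,1}$. We ask whether they are bounded in $L^{2,s}$ for larger $s$. This is the question raised by Bourgain \cite{Bou} for Schr\"odinger equations on tori.

\subsection{Earlier results, and comparison with similar equations}
G\'erard, Germain and Thomann \cite{GGT} bounded $\|u(t)\|_{L^{2,k}}$ by $C\langle t\rangle^{(k-1)/2}$. Schwinte and Thomann \cite{ST} lowered the exponent to $(k-1)/4$ for $k\geq3$. They also found unbounded orbits for a system of two equations coupled with opposite signs, see also \cite{T1,T2}. These orbits are traveling waves, which the conservation laws of \eqref{LLL} forbid, and the case of \eqref{LLL} is left open in \cite{ST}. The same question for (CR) was asked by Hani and Thomann \cite{HT}.

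For the cubic Szeg\H{o} equation, unbounded orbits come from integrability \cite{Poc,GG}, and some other resonant systems have explicit cascades \cite{BG}. On $\T^2$, the finite cascades of \cite{CKSTT,GK} lead to unbounded orbits of the resonant system \cite{Hani,HPTV}, because they can be placed on sets of frequencies which do not interact. For the full equation on $\T^2$ we refer to the recent preprint \cite{Chen}. In \eqref{LLL}, distant parts of a solution always interact. A finite cascade must therefore be controlled for all later times, or it may destroy the following ones.

\subsection{Main results}

\begin{thm}\label{main1}
There exist $s_0>1$ and $c>0$ with the following property. For every $s\ge s_0$ there is $u_0\in L^{2,s}_\E$, of arbitrarily small norm, such that the solution of \eqref{LLL} satisfies
$$\|u(t)\|_{L^{2,s}}\ge t^{c/s}\qquad\mbox{for all large }t,$$
and $\|u(t_k)\|_{L^{2,s}}\ge t_k^{c}$ along a sequence $t_k\to+\infty$.
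\end{thm}

In particular, the polynomial upper bounds of \cite{GGT,ST} cannot be replaced by subpolynomial ones. For smooth data we obtain every subpolynomial rate.

\begin{thm}\label{main2}
Let $\eta(t)>0$ tend to $0$ as $t\to+\infty$. There is $u_0\in\E$ in the Schwartz class such that the solution of \eqref{LLL} satisfies
$$\|u(t)\|_{L^{2,s_0}}\ge t^{\eta(t)}\qquad\mbox{for all large }t.$$
\end{thm}

Since $\E$ is invariant under (CR), this also answers the question of \cite{HT}.

\begin{cor}
Theorems \ref{main1} and \ref{main2} hold for {\rm(CR)} in the harmonic Sobolev spaces.
\end{cor}

We have not computed $s_0$ and $c$. The method does not reach the range $1<s<s_0$, nor a power rate for Schwartz data, and it says nothing about generic solutions.

\subsection{The mechanism}
The functions $\phi_n=(\pi n!)^{-1/2}z^ne^{-|z|^2/2}$ and their magnetic translates are stationary waves. For $n=0$ they are Gaussians, and for large $n$ they are thin rings of radius $\sqrt n$. Well separated waves behave like rigid bodies, each of which moves at right angles to the force exerted on it by the others. A ring transmits forces over long distances, even if it is too light to contribute to the Sobolev norm.

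We use a light ring of radius $N$ as a rail. Heavy Gaussians near the origin hold it in place, and another heavy Gaussian slides along it from the vicinity of the origin to the distance $2N$. The bodies are arranged so that this motion converges to a hyperbolic equilibrium. The corresponding solution of \eqref{LLL} converges exponentially to a solution which is periodic up to a phase. This gives control for all times, and allows us to superpose infinitely many such solutions.

Several of the tools are classical. We use averaging over fast phases \cite{Nei}, effective dynamics of separated solitons (see for instance \cite{GS}), the construction of multi-solitons from $t=+\infty$ \cite{Mar,T2}, Krein's signature \cite{YS}, and Nenciu's adiabatic projections \cite{Nen}. The idea of summing finite cascades at increasing scales is that of \cite{Hani,HPTV}.

\subsection{Organization of the paper}
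Section \ref{S2} introduces asymptotically periodic solutions and states the existence of one cascade, Proposition \ref{block}. Section \ref{S3} deduces the theorems from it. The remaining sections prove the proposition. Section \ref{S4} treats slowly varying linear systems, Section \ref{S5} the waves $\phi_n$, and Section \ref{S6} the system of rigid bodies. Section \ref{S7} turns the motion of the bodies into a solution of \eqref{LLL}.

\section{Asymptotically periodic solutions}\label{S2}

\subsection{Function spaces}
Write \eqref{LLL} as $\dot u=F(u)$, and set $\LL_u=\partial_t-F'(u)$, where
$$F(u)=-i\Pi(|u|^2u),\qquad F'(u)w=-i\Pi(2|u|^2w+u^2\ov w).$$
We denote the $L^2$ norm by $\|\cdot\|$. Recall from \cite{GGT} that $|u|\le\|u\|$ for $u\in\E$, and that $|\Pi f|\le\mathsf g*|f|$ with $\mathsf g=\pi^{-1}e^{-|z|^2/2}$. The space $\E_{ev}$ of even functions is invariant. The involution $\mathcal Su(z)=\ov{u(\ov z)}$ reverses time: $F\circ\mathcal S=-\mathcal S\circ F$.

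Fix $\tau,\kappa>0$ and $\vartheta\notin2\pi\Z$. Let $\PP^\pm$ be the space of $u\in L^\infty(\R,\E_{ev})$ such that
$$u(t+\tau)=e^{-i\vartheta}u(t),\qquad u(-t)=\pm\mathcal Su(t).$$
Let $\D_\kappa$ be the space of $w:\R_+\to\E_{ev}$ with finite norm $\sup e^{\kappa t}\|w(t)\|$. We use the same notation for other target spaces. Set
$$\X(\tau,\vartheta,\kappa)=\PP^+\oplus\D_\kappa,\qquad \Y(\tau,\vartheta,\kappa)=\PP^-\oplus\D_\kappa .$$
These are spaces of functions of $t\ge0$, and $u^\per$ denotes the first component of $u$. The map $F:\X\to\Y$ is a bounded cubic polynomial, uniformly in the parameters. Right inverses of $\LL_u$ are always bounded linear maps from $\Y$ to $\X$.

For $u$ in $\X$ or $\Y$, define
$$u^*(z)=\sup_t|u^\per(t,z)|+\sup_{t\ge0}e^{\kappa t}|(u-u^\per)(t,z)| .$$
The norm of $u$ lies between $\sup u^*$ and $2\|u^*\|$. Every $f\in\Y$ has a unique primitive $G_0f\in\X$. It equals $(e^{-i\vartheta}-1)^{-1}\int_t^{t+\tau}f$ on $\PP^-$ and $-\int_t^\infty f$ on $\D_\kappa$. Hence
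$$\|G_0\|\le K_0,\qquad (G_0f)^*\le K_0f^*,\qquad K_0:=\frac{\tau}{|e^{i\vartheta}-1|}+\frac1\kappa .$$

\subsection{Correction and localization}

\begin{lem}\label{newton}
Let $u\in\X$ and $K\ge1$. Assume that $\|F''\|\le K$ on the ball of radius $1/K$ around $u$, that $\LL_u$ has a right inverse $G$ of norm at most $K$, and that $\eta:=\|\dot u-F(u)\|_\Y\le K^{-3}/4$. Then there is a solution $u'\in\X$ with $\|u'-u\|_\X\le2K\eta$, and $\LL_{u'}$ has a right inverse of norm at most $2K$.
\end{lem}

\begin{proof}
The map $f\mapsto F(u+Gf)-F'(u)Gf-\dot u$ is a $\frac12$-contraction of the ball $\|f\|_\Y\le2\eta$. If $f$ is its fixed point, then $u'=u+Gf$ is a solution and $\|\LL_{u'}G-1\|\le\frac12$.
\end{proof}

The lemma also applies in $\D_\kappa$ to a vector field on $\R^k$ with a zero $x_*$. Say that an orbit $x(t)$ is \emph{$(K,\kappa)$-regular}, with $K\geq2$, if
\begin{itemize}
\item $|x(t)-x_*|\le Ke^{-\kappa t}$ for $t\geq0$;
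\item the field is bounded by $K$ in $C^2$ on the $1/K$-neighborhood of the orbit;
\item the linearized operator has a right inverse on $\D_\kappa$ of norm at most $K$.
\end{itemize}
Suppose that a second field vanishes at $x_*$ and is $\eta$-close to the first in $C^2$ on this neighborhood. Their difference at $x(t)$ is at most $CK^2\eta e^{-\kappa t}$. Lemma \ref{newton} thus gives the following.

\begin{cor}\label{persist}
If $\eta\le K^{-C}$, the second field has a $(K^C,\kappa)$-regular orbit within $K^C\eta$ of $x(t)$.
\end{cor}

\begin{lem}\label{local}
There is $c>0$ with the following property. Let $u\in\X$ be a solution and $Z\subset\C$. If $K_0|u(t,z)|^2\le c$ for $t\ge0$ and $z\notin Z$, then
$$u^*(z)\le CK_0\|u\|_\X^3\,e^{-\dist(z,Z)}.$$
\end{lem}

\begin{proof}
The function $b(z)=\sup_{t\ge0}|u(t,z)|$ also bounds $|u^\per|$. Since $u=G_0F(u)$, we get $u^*\le3K_0\,\mathsf g*(b^2u^*)$. The weight $\varrho=e^{\min(\dist(\cdot,Z),R)}$ satisfies $\varrho(z)\le e^{|z-z'|}\varrho(z')$. Therefore
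$$\sup\varrho u^*\le CK_0\|u\|^3_\X+Cc\sup\varrho u^*.$$
We absorb the last term and let $R\to\infty$.
\end{proof}

\subsection{One cascade}

\begin{prop}\label{block}
There is an integer $C_0\ge7$ with the following property. Let $N$ be a large integer, let $m$ be an integer, and assume that
$$(\log N)^{10}\le r\le N^{1/2},\qquad m\ge N^{C_0},\qquad m^2\le\Gamma\le N^{\sqrt{\log N}}.$$
Let $\vartheta\in[0,2\pi]$ lie outside a certain union of at most $N^5$ intervals of length $1/\Gamma$. Then there is $\kappa_0\in[\Gamma^{-C_0},1]$ such that, for every $\kappa\in[\kappa_0/2,\kappa_0]$, there is a solution $v\in\X(1,\vartheta,\kappa)$ with the following properties.
\begin{itemize}
\item[(i)] $\|v\|_\X\le\Gamma^{C_0}$, and $\LL_v$ has a right inverse of norm at most $\Gamma^{C_0}$.
\item[(ii)] $v^*(z)\le\Gamma^{C_0}e^{-\dist(z,Z)}$, where $Z=\{r/2\le|z|\le4N\}$.
\item[(iii)] $\|v(0)\|^2_{L^{2,s}}\le C_s(N^{2s+1}+mN^{C_0}r^{2s})$ for every $s\ge0$.
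\item[(iv)] $\|v(t)\|^2_{L^2(N\le|z|\le5N)}\ge m$ for all $t\ge\Gamma^{C_0}$.
\end{itemize}
\end{prop}

\section{Superposition of cascades}\label{S3}

In this section the period $\tau$ is an integer and $\vartheta=2\pi\sqrt2\,\tau$. We write $\X_{\tau,\kappa}$ and $\Y_{\tau,\kappa}$. Note that $\X_{\tau,\kappa}\subset\X_{q\tau,\kappa'}$ if $q$ is a positive integer and $\kappa'\le\kappa$.

\begin{df}
Let $K\ge10$. A solution $u$ is \emph{$K$-controlled} if
\begin{itemize}
\item $u\in\X_{\tau,\kappa}$ for some $\tau\le K$ and $\kappa\ge1/K$;
\item $\|u(t)\|\le K$ and $u^*(z)\le e^{K-|z|}$;
\item $\LL_{u^\per}$ has a right inverse from $\PP^-$ to $\PP^+$ of norm at most $e^K$.
\end{itemize}
\end{df}

The zero solution is $10$-controlled.

\subsection{Passing to a longer time scale}

\begin{lem}\label{longer}
There is $C_1$ with the following property. Let $u\in\X_{\tau,\kappa}$ be $K$-controlled, and let $\Xi\geq K$ satisfy $\mathsf B:=(K+\log\Xi)^{C_1}\le\Xi$. For all primes $q\le\Xi$ with at most $\mathsf B$ exceptions, and all $\kappa_0\in[1/\Xi,1/K]$, there is $\kappa'\in[\kappa_0/2,\kappa_0]$ such that $\LL_u$ has a right inverse on $\Y_{q\tau,\kappa'}$ of norm at most $e^{\mathsf B}$.
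\end{lem}

\begin{proof}
\underline{Step 1: the resolvent of the monodromy.} Let $S$ be the propagator of $F'(u^\per)$. Let $M$ be the complexification of the real linear map $e^{i\vartheta}S(\tau,0)$, and set $\ell=K^3+\log\Xi$. Over one period, $\|S\|\le e^{CK^3}$.

Let $\Pi_n$ project onto the span of $\phi_0,\dots,\phi_{n-1}$. The decay of $u^*$ gives $\|(1-\Pi_n)F'(u^\per)\|\le Ce^{2K-\sqrt n}$. The polynomial $p(\zeta)=\zeta^2-2\zeta\cos\vartheta+1$ annihilates multiplication by $e^{i\vartheta}$, and $S(\tau,0)-1=\int_0^\tau F'(u^\per)S$. Hence the singular values of $p(M)$ satisfy $s_n\le e^{C\ell-c\sqrt n}$. By Weyl's inequality, its eigenvalues $\lambda_n$ satisfy a bound of the same form. By \cite[Chapter V, Theorem 5.1]{GoK},
$$\big\|(1-p(M)/\lambda)^{-1}\big\|\le\prod_n\frac{1+s_n/|\lambda|}{|1-\lambda_n/\lambda|}.$$
At most $C\ell^2$ eigenvalues exceed $\Xi^{-8}/2$ in modulus. If $|\lambda|\le9$ and $\lambda$ is at distance at least $\Xi^{-8}$ from these and from $0$, the product is at most $e^{C\ell^3}$. Now
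$$(\zeta-M)^{-1}=(\zeta+M-2\cos\vartheta)\big(p(\zeta)-p(M)\big)^{-1}.$$
We conclude that
\begin{equation}\label{res}
\|(\zeta-M)^{-1}\|\le e^{C\ell^3}\quad\mbox{for $|\zeta|\le2$ outside $C\ell^2$ discs of radius $\Xi^{-4}$}.
\end{equation}

\noindent\underline{Step 2: periodic data.} Nontrivial roots of unity of distinct prime orders $\le\Xi$ are at least $\Xi^{-2}$ apart. So, after excluding $C\ell^2$ primes, \eqref{res} holds whenever $\zeta^q=1$ and $\zeta\ne1$.

Decompose $f\in\PP^-$, of period $q\tau$, into eigenvectors of the complexification of $f\mapsto e^{i\vartheta}f(\cdot+\tau)$. The eigenvalues are $q$-th roots of unity $\zeta$. The component with $\zeta=1$ is covered by the hypothesis. The others are solved by Duhamel's formula and $(\zeta-M)^{-1}$. We take the real part of the sum $w$ and average it with $\mathcal Sw(-t)$. This gives a right inverse of $\LL_{u^\per}$ at period $q\tau$, of norm at most $e^{C\ell^3}$.

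\medskip
\noindent\underline{Step 3: decaying data.} Choose $\kappa'$ so that the circle $|\zeta|=e^{-\kappa'\tau}$ is at distance at least $\Xi^{-4}$ from the discs. On this circle set
$$\mathcal G(k)=\frac1{2\pi i}\oint\zeta^{k-1}(\zeta-M)^{-1}d\zeta,\qquad k\in\Z.$$
Then $\mathcal G(k+1)-M\mathcal G(k)=\delta_{k,0}$. Moving the circle gives $\|\mathcal G(k)\|\le e^{C\ell^3}e^{-\kappa'\tau k-c\Xi^{-4}|k|}$. Thus $w_n=\sum_l\mathcal G(n-l)f_l$ solves $w_{n+1}-Mw_n=f_n$. With Duhamel's formula, this yields a right inverse of $\LL_{u^\per}$ on $\D_{\kappa'}$ of norm at most $e^{C\ell^3}$.

Next, $\|F'(u)-F'(u^\per)\|\le Ce^{2K-t/K}$. A Neumann series therefore solves $\LL_uw=f\in\D_{\kappa'}$ for $t\ge t_0=CK\ell^3$. Solving backwards on $[0,t_0]$ costs a factor $e^{CK^2t_0}$. Finally, the error $(F'(u)-F'(u^\per))w$ created by the periodic function $w$ of Step 2 lies in $\D_{\kappa'}$, and is removed in the same way.
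\end{proof}

\subsection{Adding a cascade}

\begin{prop}\label{step}
There is an integer $C_2\geq10$ with the following property. Let $u$ be $K$-controlled. Let $N,m$ be integers, with $N$ large, and assume that
$$(K+\log T)^{C_2}\le r\le N^{1/2},\qquad N^{C_0}\le m\le T\le N^{(\log N)^{1/3}}.$$
Then there is a $T^{C_2}$-controlled solution $u'$ such that
\begin{align}
&\|u'(0)-u(0)\|^2_{L^{2,s}}\le C_s\Big(\frac1N+\frac{N^{2s+1}+mN^{C_0}r^{2s}}T\Big)&&\mbox{for }s\ge0,\label{st1}\\
&\|u'(t)-u(t)\|_{L^2(|z|\le r/10)}\le e^{-r/5}&&\mbox{for }t\ge0,\label{st2}\\
&\|u'(t)\|^2_{L^2(N\le|z|\le5N)}\ge\frac m{4T}&&\mbox{for }t\ge T^{C_2}.\label{st3}
\end{align}
\end{prop}

\begin{proof}
Take $\Gamma=T^2$ and $\Xi=2T\Gamma^{C_0}$. If $C_2$ is large, then $\mathsf B\le r/1000$. There are at least $N^6$ primes $q\in[T/\tau,2T/\tau]$. Since $\sqrt2$ is badly approximable, the angles $2\pi\sqrt2\,q\tau$ are $c/T$-separated modulo $2\pi$. Each interval of Proposition \ref{block} thus excludes at most one of them. Fix a prime $q$ excluded neither there nor in Lemma \ref{longer}.

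The scaling $v\mapsto(q\tau)^{-1/2}v(\cdot/q\tau)$ preserves the equation. Apply it to the solution given by Proposition \ref{block}, with the rescaled rate $\kappa'$ chosen by Lemma \ref{longer}. We obtain solutions $u,v\in\X_{q\tau,\kappa'}$ such that $\LL_u$ and $\LL_v$ have right inverses $G_u,G_v$ of norm at most $e^{r/1000}$. Moreover $K_0\le C\Xi^2$, and
$$u^*(z)\,v^*(z')\le\Gamma^{C_0}e^{K-r/2+|z-z'|}.$$
Since $|\Pi f|\le\mathsf g*|f|$, it follows that
$$\|F(u+v)-F(u)-F(v)\|_\Y+\|F'(u)G_0F'(v)\|+\|F'(v)G_0F'(u)\|\le e^{-r/3}.$$
Using $G_u=G_0+G_0F'(u)G_u$ and the same identity for $v$, we find
$$\big(\partial_t-F'(u)-F'(v)\big)(G_u+G_v-G_0)=1-F'(v)G_0F'(u)G_u-F'(u)G_0F'(v)G_v .$$
The operator $F'(u+v)-F'(u)-F'(v)$ also has norm at most $e^{-r/3}$. Hence $\LL_{u+v}$ has a right inverse of norm at most $e^{r/100}$. Lemma \ref{newton} gives a solution $u'=u+v+h$ with $\|h\|_\X\le e^{-r/4}$, and a right inverse of $\LL_{u'}$. Taking periodic parts gives a right inverse of $\LL_{(u')^\per}$.

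For $|z|>5N$ we have $|u'|\le e^{-r/5}$. Lemma \ref{local} then yields $(u')^*\le e^{6N-|z|}$, so $u'$ is $T^{C_2}$-controlled. We bound $h(0)$ by its $L^2$ norm on $|z|\le7N$, and by $3e^{6N-|z|}$ elsewhere. This gives $\|h(0)\|_{L^{2,s}}\le C_s/N$. The three estimates now follow from (ii)--(iv) of Proposition \ref{block}.
\end{proof}

\subsection{Proof of Theorems \ref{main1} and \ref{main2}}
Starting from the zero solution, apply Proposition \ref{step} repeatedly, with parameters $N_k,r_k,m_k,T_k$ chosen below. Call the solutions $u^{(k)}$, and set $t_k=T_k^{C_2}$. Suppose that $u^{(k)}(0)\to u_0$ in $L^2$. Then $u^{(k)}(t)\to u(t)$ for each $t$, where $u$ is the solution with datum $u_0$. Since $r_{j+1}\ge t_j^{C_2}$, the estimates \eqref{st2} and \eqref{st3} give
\begin{equation}\label{low}
\|u(t)\|_{L^{2,s}}\ge\tfrac14N_k^s\,(m_k/T_k)^{1/2}\qquad\mbox{for all }t\ge t_k .
\end{equation}
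Set $s_0=2C_0+25$.

For Theorem \ref{main1}, let $N_1$ be large in terms of $s$, and take
$$r_k=N_k^{1/2},\qquad m_k=\lceil N_k^{s/2}\rceil,\qquad T_k=N_k^{2s+2},\qquad N_{k+1}=\lceil t_k^{3C_2}\rceil .$$
The right-hand side of \eqref{st1} is at most $C_s/N_k$. So the data converge in $L^{2,s}$, to a limit which is small if $N_1$ is large. By \eqref{low},
$$\|u(t)\|_{L^{2,s}}\ge N_k^{s/5}\ge t_k^{1/(20C_2)}\qquad\mbox{for }t\ge t_k.$$
Since $t_{k+1}\le t_k^{12C_2^2s}$, both assertions follow.

For Theorem \ref{main2}, let $\ell_k\ge2C_0+2$ be a nondecreasing unbounded sequence of integers, and take
$$r_k=N_k^{1/\ell_k},\qquad m_k=N_k^{\ell_k-C_0-1},\qquad T_k=N_k^{\ell_k},\qquad N_{k+1}=t_k^{2C_2\ell_{k+1}} .$$
The hypotheses of Proposition \ref{step} hold if $N_1$ is large and $\ell_k\le(\log N_k)^{1/4}$. For each $s$, the right-hand side of \eqref{st1} is at most $C_sN_k^{-1/2}$ for large $k$. Hence $u_0$ lies in every $L^{2,s}_\E$, and so in the Schwartz class. By \eqref{low},
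$$\|u(t)\|_{L^{2,s_0}}\ge N_k\ge t^{1/(2C_2^3\ell_{k+1}^3)}\qquad\mbox{for }t_k\le t\le t_{k+1}.$$
We set $\ell_{k+1}=\ell_k+1$ if $\ell_k+1\le(\log N_k)^{1/4}$ and $2C_2^3(\ell_k+1)^3\sup_{t\ge t_k}\eta(t)\le1$, and $\ell_{k+1}=\ell_k$ otherwise. Then $\ell_k\to\infty$, and the theorem follows. \qed

\section{Slowly varying linear Hamiltonian systems}\label{S4}

From now on $X\la Y$, or $X=\Ot(Y)$, means $|X|\le\Gamma^CY$, where $\Gamma$ is a large parameter. In Section \ref{S6} the large parameter will be $N$ instead. There is also a small parameter $\eps$. Only finitely many exponents $C$ occur, and none of them depends on $\eps$. We assume that $\eps\le\Gamma^{-C'}$, where $C'$ is large in terms of these exponents. Bounds on derivatives and finite differences are understood up to a fixed large order.

Let $\mathcal Z$ be a complex Hilbert space, viewed as a real space with symplectic form $\Omega=\operatorname{Im}\langle\cdot,\cdot\rangle$. In an orthonormal basis, vectors of its complexification have coordinates $(d_k,\tilde d_k)$, and the real vectors are those with $\tilde d_k=\ov{d_k}$. Symplectic maps preserve the Krein form $\mathsf K=\sum|d_k|^2-|\tilde d_k|^2$.

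Fix $\gamma\ga1$ and five compact subsets of a fixed disc, at mutual distance at least $\gamma$:
$$\Sigma_0=\{1\},\qquad\Sigma_+=\ov{\Sigma_-}\subset\{|\zeta|=1\},\qquad\Sigma_s\subset\{|\zeta|\le1-\gamma\},\qquad\Sigma_u\subset\{|\zeta|\ge1+\gamma\}.$$

\begin{df}
A real linear operator $L$ on $\mathcal Z$ is \emph{split} if
\begin{itemize}
\item $\|(\zeta-L)^{-1}\|\la1$ at distance at least $\gamma/4$ from the five sets;
\item $\mathsf K(w)\ga\|w\|^2$ on the range of $P^+$.
\end{itemize}
Here $P^0,P^\pm,P^s,P^u$ are the Riesz projections of $L$ attached to the five sets.
\end{df}

This property is preserved by perturbations of size $\Ot(\eps)$, by finite orthogonal sums, and by restriction to a summand of such a sum.

\begin{lem}\label{adiab}
Let $A(t)$ be infinitesimally symplectic on $\mathcal Z$, let $B(t)$ act on $\R^k$, and let $E(t):\R^k\to\mathcal Z$ be $\Ot(1)$. Assume that the propagators $S$ of $A$ and $\sigma$ of $B$ are $\Ot(1)$ on intervals of length one. Let $\eps^{50}\le\kappa\le\eps$, and suppose that:
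\begin{itemize}
\item[(a)] the operators $L_n=S(n+1,n)$ are split, and their differences in $n$ satisfy $\|\Delta^jL_n\|\la\eps^j$;
\item[(b)] $P_n^0=E(n+1)b_n+\Ot(\eps)$ for some linear maps $b_n=\Ot(1)$;
\item[(c)] $\|\dot E-AE+EB\|\le\eps^{100}$;
\item[(d)] $\partial_t-B$ has a right inverse on $\D_\kappa$ of norm at most $\eps^{-50}$.
\end{itemize}
Then $\partial_t-A$ has a right inverse on $\D_\kappa$ of norm at most $\eps^{-51}$.

Suppose moreover that $A,B,E$ are $1$-periodic, and that for two isometric involutions $\mathcal S,\mathsf s$,
$$A(-t)\mathcal S=-\mathcal SA(t),\qquad B(-t)\mathsf s=-\mathsf sB(t),\qquad E(-t)\mathsf s=\mathcal SE(t).$$
Then the statement remains true if, in {\rm(d)} and in the conclusion, the right inverses map $\PP^-$ to $\PP^+$, with $\tau=1$ and $\vartheta=0$.
\end{lem}

\begin{proof}
All constructions below are linear in the datum $f$. We take $f$ of norm one, and we measure sequences with the weight $e^{\kappa n}$.

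\medskip
\noindent\underline{Step 1: reduction to sequences.} Set
$$f_n=\int_n^{n+1}S(n+1,t)f(t)\,dt,\qquad h(t)=\sigma(t,n+1)b_nf_n\quad\mbox{for }n\le t<n+1.$$
It suffices to find $w_n=\Ot(\kappa^{-1})$ such that
\begin{equation}\label{seq}
w_{n+1}-L_nw_n=(1-P_n^0)f_n+\Ot(\eps).
\end{equation}
Indeed, by (b) and (c), the right-hand side equals $(f-Eh)_n+e_n$ with $e_n=\Ot(\eps)$. Hence the solution of $(\partial_t-A)w=f-Eh+S(t,n+1)e_n$ on $[n,n+1]$ joins $w_n$ to $w_{n+1}$. Solve $(\partial_t-B)\xi=h$ by (d). Then (c) gives $(\partial_t-A)(w+E\xi)=f+\Ot(\eps)$, and a Neumann series concludes.

In the periodic case, solve \eqref{seq} by the constant sequence $(1-L_0)^{-1}(1-P_0^0)f_0$. Then average $(w,h)$ with $(\mathcal Sw(-t),-\mathsf sh(-t))$ before applying (d). From now on we treat the decaying case. We may work in the complexification and take real parts at the end.

\medskip
\noindent\underline{Step 2: the hyperbolic part.} Let $\mathcal G_n(k)=L_n^{k-1}P_n^s$ for $k\ge1$, and $\mathcal G_n(k)=-L_n^{k-1}P_n^u$ for $k\le0$. Contour integrals give
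$$\|\mathcal G_n(k)\|\la e^{-c\gamma|k|},\qquad\|\mathcal G_{n+1}(k)-\mathcal G_n(k)\|\la\eps e^{-c\gamma|k|}.$$
So $w_n=\sum_{l\ge0}\mathcal G_n(n-l)f_l$ satisfies $w_{n+1}-L_nw_n=(P_n^s+P_n^u)f_n+\Ot(\eps)$.

\medskip
\noindent\underline{Step 3: adiabatic projections.} We follow Nenciu's method \cite{Nen}. Let $\OO_k$ be the class of operator sequences whose $j$-th differences are $\Ot(\eps^{k+j})$. We claim that for each $k\geq1$ there are projections $P\in P^++\OO_1$ such that
$$D_n:=L_n^{-1}P_{n+1}L_n-P_n\in\OO_k .$$
For $k=1$ take $P=P^+$. Assume the claim for $k$. Since $P+D$ is a projection, $PD+DP+D^2=D$. So the diagonal blocks of $D$ with respect to $P^+$ lie in $\OO_{k+1}$. Integrating around $\Sigma_+$, set
$$Q=\frac1{2\pi i}\oint(\zeta-L)^{-1}[P^+,LD](\zeta-L)^{-1}d\zeta\in\OO_k .$$
This operator is off-diagonal, and $Q-L^{-1}QL$ is the off-diagonal part of $D$. Therefore the defect of $P+Q$ lies in $\OO_{k+1}$, and so does $(P+Q)^2-(P+Q)$. Replacing $P+Q$ by its Riesz projection near $1$ changes it by an element of $\OO_{k+1}$. This proves the claim for $k+1$.

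\medskip
\noindent\underline{Step 4: the elliptic part.} Take $k=100$. On the range of $P_n$, the function $\sqrt{\mathsf K}$ is a norm, equivalent to the original one up to $\Ot(1)$. Since $L_n$ is symplectic, $P_nL_n^{-1}$ maps the range of $P_{n+1}$ to that of $P_n$ with norm $1+\Ot(\eps^{100})$ for $\sqrt{\mathsf K}$. As $\kappa\ge\eps^{50}$, the recursion
$$w_n=P_nL_n^{-1}(w_{n+1}-P_{n+1}f_n)$$
can be summed from $n=\infty$, and gives $w_n=\Ot(\kappa^{-1})$. This sequence satisfies $w_{n+1}-L_nw_n=P^+_nf_n+\Ot(\eps)$. Its conjugate takes care of $P^-$. Adding the three sequences gives \eqref{seq}.
\end{proof}

\section{Gaussians and rings}\label{S5}

In the orthonormal basis $(\phi_n)$, one has \cite{GHT,GGT}
\begin{equation}\label{prod}
\Pi(\phi_m\phi_n\ov{\phi_l})=\frac1{2\pi}\frac{(m+n)!}{2^{m+n}\sqrt{k!\,l!\,m!\,n!}}\,\phi_k,\qquad k=m+n-l,
\end{equation}
and the product vanishes if $k<0$. Set $\nu_n=\frac{(2n)!}{2\pi4^n(n!)^2}$. The magnetic translations $R_\alpha u=u(z+\alpha)e^{(\ov z\alpha-z\ov\alpha)/2}$ commute with $F$. Hence
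\begin{equation}\label{body}
u=(\omega/\nu_n)^{1/2}e^{-i\theta}R_{-z_0}\phi_n
\end{equation}
satisfies $F(u)=-i\omega u$. We call $u$ a \emph{body}, of frequency $\omega$, mass $\mu=\omega/\nu_n$ and center $z_0$. It is a \emph{Gaussian} if $n=0$ and a \emph{ring} otherwise. Its \emph{core} is the circle, or point, $|z-z_0|=\sqrt n$. The \emph{gap} between two bodies is the distance between their cores.

\subsection{The linearized operator}
In the frame rotating with the phase, the linearized equation at a body is governed by $\omega\mathcal A_n$, where $\mathcal A_n=i+\nu_n^{-1}F'(\phi_n)$. The block structure of this operator, and its instability for $n\geq2$, appear in \cite{GHT,GGT}. We need quantitative information for large $n$.

Let $x_0$ be the positive zero of the decreasing function $\Phi(x)=2e^{-x^2/4}+e^{-x^2/2}-1$. Say that $n$ is \emph{admissible} if $n=0$, or if $n$ is large, even and $\dist(x_0\sqrt n,\Z)\ge\frac14$. Every large number is within $1$ of $\sqrt n$ for some admissible $n$.

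\begin{lem}\label{spec}
Let $n$ be admissible. The generalized kernel of $\mathcal A_n$ is the four-dimensional tangent space to the family \eqref{body}, and $\mathcal A_n^2$ vanishes on it. On an invariant complement, $\mathcal A_n$ is diagonalizable. The projections and changes of basis involved are bounded by $(2+n)^C$. The nonzero spectrum consists of:
\begin{itemize}
\item[(i)] eigenvalues whose real part is at least $n^{-2}$ in modulus, present only if $n>0$;
\item[(ii)] numbers $\pm i\lambda$ with $\lambda$ in a compact set $\sigma_n\ni-1$. On the span of the eigenvectors of the numbers $-i\lambda$, one has $\mathsf K\ge(2+n)^{-C}\|\cdot\|^2$.
\end{itemize}
Moreover $\sigma_0\subset[-1,-\frac12]$, and $\sigma_n\subset[-2,-cn^{-1/4}]\cup\{\frac1{n+1}\}$ for $n>0$. The value $\frac1{n+1}$ does not occur on $\E_{ev}$. For $\eta<\frac12$, at most $2n+C|\log\eta|$ points of $\sigma_n$ are at distance more than $\eta$ from $-1$.
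\end{lem}

\begin{proof}
By \eqref{prod}, $\Pi(|\phi_n|^2\phi_k)=\nu_n\alpha_k\phi_k$ and $\Pi(\phi_n^2\ov{\phi_{n\mp j}})=\nu_n\beta_j\phi_{n\pm j}$, where
$$\alpha_{n+j}=\prod_{l=1}^j\frac{2n+l}{2n+2l},\qquad\alpha_{n-j}=\prod_{l=0}^{j-1}\frac{2n-2l}{2n-l},\qquad\beta_j=\beta_j(n)=\frac{n!}{\sqrt{(n+j)!(n-j)!}} .$$
On $\C\phi_n$ the operator is $d\mapsto-i(d+\ov d)$, whose square is zero. For $k>2n$ it multiplies $\phi_k$ by $-i(2\alpha_k-1)$, and $\alpha_{k+1}\le\frac34\alpha_k$ for $k\geq 2n$. If $n=0$, then $\alpha_k=2^{-k}$ and the lemma follows.

Let $n$ be large and $1\le j\le n$. Write $\alpha_\pm=\alpha_{n\pm j}$, $\beta=\beta_j$ and $e=\alpha_++\alpha_--1$. In the coordinates $(d_{n+j},\tilde d_{n-j})$, the operator is $-i$ times
$$(\alpha_+-\alpha_-)\,\mathrm{Id}+\begin{pmatrix}e&\beta\\-\beta&-e\end{pmatrix}.$$
The eigenvalues of this matrix are $\alpha_+-\alpha_-\pm\sqrt{e^2-\beta^2}$. The remaining blocks are the conjugates of these. All blocks are mutually orthogonal, for the scalar product and for $\mathsf K$.

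For $j=1$ the eigenvalues are $0$ and $-\frac1{n+1}$, with eigenvectors $(1,-\beta)$ and $(\beta,-1)$, and $\beta^2=\frac n{n+1}$. The first corresponds to the translations. The second has $\mathsf K=-\frac1{n+1}$, so its conjugate contributes $\frac1{n+1}$ to $\sigma_n$. These vectors are odd.

We claim that $\beta-e\ge cn^{-2}$ for $j\ge2$. We have
$$\beta-e=(1-\alpha_+)(1-\alpha_-)-(\alpha_+\alpha_--\beta).$$
Also $\alpha_+\alpha_-=\beta_j(n)^2/\beta_j(2n)^2$ and $\log\beta_j(n)=-\sum_{l\le j}\operatorname{artanh}\frac{2l-1}{2n+1}$. Hence
$$\log\frac{\alpha_+\alpha_-}\beta=\sum_{l=1}^j\Big(2\operatorname{artanh}\frac{2l-1}{4n+1}-\operatorname{artanh}\frac{2l-1}{2n+1}\Big)\le\frac{j^2}{8n^2},$$
because the terms of degree at least $3$ in the Taylor series contribute negatively. Thus $\alpha_+\alpha_--\beta\le\alpha_-j^2/(8n^2)$.

If $j\le\sqrt n/10$, then $1-\alpha_\pm\ge0.99\,j(j\pm1)/(4n)$. Since $j^2-1\ge3$, this gives $\beta-e\ge j^2/(20n^2)$. If $j>\sqrt n/10$, then $(1-\alpha_+)(1-\alpha_-)\ge c$, while $\alpha_-\le e^{-j(j-1)/4n}$ makes the subtracted term at most $C/n$. The claim follows.

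For $j\le10\sqrt n$, expanding the products gives
$$\log\alpha_\pm=-\frac{j^2}{4n}\mp\Big(\frac j{4n}-\frac{j^3}{8n^2}\Big)+O(n^{-1}),\qquad\log\beta=-\frac{j^2}{2n}+O(n^{-1}).$$
Therefore $e+\beta=\Phi(j/\sqrt n)+O(n^{-1})$ and $\alpha_+-\alpha_-=O(n^{-1/2})$. For $j>10\sqrt n$, monotonicity gives $\alpha_\pm,\beta\le10^{-3}$. By admissibility, $|e+\beta|\ge cn^{-1/2}$ in all cases.

If $2\le j<x_0\sqrt n$, then $\beta^2-e^2\ge cn^{-5/2}$, which gives (i). If $j>x_0\sqrt n$, then $e<-\beta$ and $\sqrt{e^2-\beta^2}\ge cn^{-1/4}$. The eigenvalue $\lambda=\alpha_+-\alpha_--\sqrt{e^2-\beta^2}$ then lies in $[-2,-cn^{-1/4}]$. Its eigenvector is $(1,\beta/(|e|+\sqrt{e^2-\beta^2}))$, for which $\mathsf K\ge cn^{-1/4}$. This gives (ii).

In each block with $j\geq1$ the two eigenvalues are at least $n^{-2}$ apart. This bounds the changes of basis.
\end{proof}

\subsection{The interaction of two bodies}
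Let $\rho=\sqrt n>0$ and $x=|z|-\rho$. Then
\begin{equation}\label{profile}
\log\frac{|\phi_n(z)|^2}{|\phi_n(\rho)|^2}=2\rho^2\log(1+x/\rho)-2\rho x-x^2 .
\end{equation}
This is always at most $-x^2$, and it equals $-2x^2+O(|x|^3/\rho)$ for $|x|\le\rho/2$. By Stirling's formula, $|\phi_n(\rho)|^2/\nu_n\to\sqrt2$.

\begin{lem}\label{contact}
Let $u_1$ be a Gaussian, and let $u_2$ be a Gaussian or a ring of radius $\rho$. In the second case, fix the side of the ring on which $u_1$ lies. Consider $V=\int|u_1|^2|u_2|^2$ as a function of the gap $g$. If $d\to\infty$, $d^3/\rho\to0$ and $d\le g\le10d$, then
$$V\sim c\,\omega_1\omega_2e^{-bg^2},\qquad V^{(k)}\sim(-2bg)^kV,$$
where $b=\frac12$ for two Gaussians and $b=\frac23$ otherwise. For $g\ge10d$ one has $|V^{(k)}|\le C_k\omega_1\omega_2e^{-g^2/3}$.
\end{lem}

\begin{proof}
For two Gaussians the integral is explicit. Otherwise, let all derivatives fall on $|u_1|^2$. If $g\le10d$, the points at distance more than $20d$ from the center of $u_1$ contribute $O(\omega_1\omega_2e^{-300d^2})$. On the remaining disc, \eqref{profile} gives $|u_2|^2=(\sqrt2+o(1))\omega_2e^{-2x^2}$, where $x$ is now the distance to the tangent line of the core at the point nearest to $u_1$. The resulting integral is Gaussian, and gives the asymptotics. The last bound follows from the upper bound $-x^2$ in \eqref{profile}.
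\end{proof}

\section{A system of rigid bodies}\label{S6}

\subsection{The configuration}
Let $N,r,m,\Gamma$ be as in Proposition \ref{block}. We use three more absolute constants, which are fixed in the following order.
\begin{itemize}
\item The integer $k_0$ bounds the degree of some trigonometric polynomials in Section \ref{S7}.
\item The integer $C_\Lambda$ defines $\Lambda=N^{C_\Lambda}$.
\item The number $C_*$ defines $\delta=\Gamma^{-C_*}=e^{-d^2}$.
\end{itemize}
The constant $C_0$ is chosen after these, and $N$ is large in terms of all of them. Since $d\le C(\log N)^{3/4}$, we have $e^{O(d)}=N^{o(1)}$ and $d^3=o(r)$.

There are nine bodies. Two rings $\mathcal C_{in},\mathcal C_{out}$, of radii $\rho_{in},\rho_{out}$, are centered at $0$ and do not move. The seven moving bodies are:
\begin{itemize}
\item two rings $\mathcal C_1,\mathcal C_2$ of radii $\rho_1,\rho_2$ and centers $\xi_1,\xi_2$, and a Gaussian $\xi_3$ (the light bodies);
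\item a Gaussian $y$ (the satellite);
\item three Gaussians $a_0,a_1,a_2$ (the anchors).
\end{itemize}
We denote a Gaussian by its center. The frequencies are $\omega_j^0=\vartheta+2\pi q_j$. For the four rings and $\xi_3$, the integers $q_j$ are $k_0,\dots,k_0^5$. For the satellite $q_j=m$, and for $a_l$ it is $m\Lambda^2k_0^l$. Thus $\omega^0_j\le\Gamma$, and
\begin{equation}\label{lac}
k\cdot q\ne0\qquad\mbox{for }k\in\Z^9,\quad0<\textstyle\sum|k_j|<k_0 .
\end{equation}

At equilibrium, the cores will cross the positive real axis in the order
$$\mathcal C_{in},\ a_0,\ \mathcal C_1,\ a_1,\ a_2,\ \mathcal C_2,\quad\mathcal C_2,\ \xi_3,\ \mathcal C_1,\ y,\ \mathcal C_{out}.$$
Consecutive distinct bodies are said to be \emph{in contact}. The nine contacts form a weak chain and a strong loop, with gaps $g_1,\dots,g_9$:
$$\mathcal C_{in}\overset{g_1}{-}a_0\overset{g_2}{-}\mathcal C_1\overset{g_3}{-}y\overset{g_4}{-}\mathcal C_{out},\qquad\mathcal C_1\overset{g_5}{-}a_1\overset{g_6}{-}a_2\overset{g_7}{-}\mathcal C_2\overset{g_8}{-}\xi_3\overset{g_9}{-}\mathcal C_1 .$$
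Let $V_e$ be the function of Lemma \ref{contact} for the contact $e$, and let $H=\sum_eV_e(g_e)$. With $z=(a,y,\xi)\in\C^7$, we study the system
\begin{equation}\label{ode}
\mu_jz_j'=i\delta^{-1}\nabla_{z_j}H .
\end{equation}
The strong loop will clamp the rail $\mathcal C_1$ to the anchors. The ring $\mathcal C_{out}$ will create a saddle point at the far end of the rail.

To obtain even functions, we add the mirror image $u_j(-z)$ of each moving body. Say that the resulting sixteen bodies are \emph{separated} if
\begin{itemize}
\item all cores lie in $\{r-2<|z|<3N\}$;
\item each gap between a Gaussian and a ring exceeds $1.21d$, and every other gap exceeds $1.4d$;
\item the gap between a moving body and any mirror image exceeds $r$.
\end{itemize}

\begin{prop}\label{mech}
There are admissible radii, independent of $\vartheta\in[0,2\pi]$, and a constant $C$, independent of $C_*$, such that the following holds.
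\begin{itemize}
\item[(i)] $H$ has a critical point $z^*\in\R^7$ with $y^*=2N+O(r)$. The Hessian of $H|_{\R^7}$ at $z^*$ is at least $\delta\Gamma^{-C}$.
\item[(ii)] For some $\kappa_1\in[\Gamma^{-C},1]$ and all $\kappa\in[\kappa_1/2,\kappa_1]$, the system \eqref{ode} has a $(\Gamma^C,\kappa)$-regular orbit tending to $z^*$. It satisfies $|y(0)|\le11r$, and $|a_l|\le2r$ at all times.
\item[(iii)] Within $\Gamma^{-C}$ of this orbit, the bodies are separated and all gaps other than contacts and their mirror images exceed $2.4d$. There, $H/\delta$ and its derivatives up to a fixed order are bounded by $\Gamma^C$.
\end{itemize}
\end{prop}

\subsection{Proof of Proposition \ref{mech}}
In this proof $\la$ refers to powers of $N$. The exponents never depend on $C_*$ or $m$. In Steps 1--3 they do not depend on $C_\Lambda$ either.

\medskip
\noindent\underline{Step 1: the equilibrium.} For a contact $e$ between bodies $j$ and $l$, define $g_e^0$ by requiring that $q_jq_le^{-b(g_e^0)^2}$ equal $\delta$ if $e\le4$, and $\Lambda\delta$ if $e\ge5$. Then $g_e^0=(1+O(1/C_*))d/\sqrt b$. This is close to $1.22d$ or to $1.41d$. Choose admissible radii such that each of the relations
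$$\rho_{in}=r,\qquad\rho_1=N,\qquad\rho_{out}=\rho_{in}+2\rho_1+\sum_{e\le4}g_e^0,\qquad\rho_2=\rho_1-\frac12\sum_{e\ge5}g_e^0$$
holds up to an error of at most $1$.

For real $z$, the only constraints on the gaps are the values of $\sum_{e\le4}g_e$ and $\sum_{e\ge5}g_e$. So $z$ is critical when the forces $-V_e'(g_e)$ have a common value on the chain and a common value on the loop. By Lemma \ref{contact}, the logarithms of the forces decrease at a rate comparable to $d$. Hence there is a critical point $z^*$ with gaps $g_e^*=g_e^0+O(1)$. Write
$$H=\delta\big(\Lambda h_s(a,\xi)+h_w(a,y,\xi)\big),$$
where the two terms come from the loop and from the chain. The point $z^*$ is critical for each of them. For $g_e=g_e^*+O(1)$, each of the nine summands of $h_s$ and $h_w$ has derivatives of size $N^{o(1)}$.

At $z^*$ the Hessian has no term mixing real and imaginary displacements. On real displacements it is $\sum_eV_e''(\delta g_e)^2$. The contacts connect every body to $\mathcal C_{in}$, so (i) follows. In the same way, $\partial_\xi^2h_s\ga1$ on real displacements.

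Now consider imaginary displacements of $\xi$. Let $x_0,\dots,x_4$ be the positions $a_1,\xi_1,\xi_3,\xi_2,a_2$. Let $\eta_0,\dots,\eta_4$ be their imaginary displacements, with $\eta_0=\eta_4=0$. Let $\mathsf f=N^{o(1)}$ be the common force in $h_s$. The transverse Hessian of a radial function $V(\varrho)$ is $V'(\varrho)/\varrho$. The first two contacts of this path are inside a ring, and the last two are outside. Hence $\partial^2_\xi h_s$ is the form
$$\mathsf f\sum_{l=0}^3\frac{(\eta_{l+1}-\eta_l)^2}{x_{l+1}-x_l},\qquad\mbox{with determinant}\qquad\frac{\mathsf f^3(a_2-a_1)}{\prod_l(x_{l+1}-x_l)} .$$
Therefore $\|(\partial_\xi^2h_s)^{-1}\|\la1$ at $z^*$.

\medskip
\noindent\underline{Step 2: the satellite alone.} Freeze all the other bodies at $z^*$. Set $v_e=V_e/\delta$ and consider
\begin{equation}\label{sat}
y'=i\nabla_y\big(v_3(g_3)+v_4(g_4)\big),\qquad g_3=|y-\xi_1^*|-\rho_1,\quad g_4=\rho_{out}-|y| .
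\end{equation}
We parametrize a branch of the energy level of $y^*$ by $x=g_4-g_4^*\ge0$. We have $0\le v_4(g_4)\le v_4(g_4^*)\le Cv_3(g_3^*)$, while $v_3(g_3^*-1)/v_3(g_3^*)\to\infty$. So the energy determines $g_3=g_3(x)\in[g_3^*-1,g_3^*]$. Set
$$\mathsf e(x)=|y-\xi_1^*|+\xi_1^*-|y|=g_3(x)-g_3^*+x .$$
The equality of the forces gives $\mathsf e(0)=\mathsf e'(0)=0$. For $x\le2$ we have $\mathsf e''=(v_4''+v_3''(g_3')^2)/|v_3'|=N^{o(1)}$. For $x\ge2$ we have $\mathsf e\ge1$.

Since $\xi_1^*-\rho_1=r+O(d)$, the triangle with sides $\xi_1^*$, $\rho_1+g_3$ and $\rho_{out}-g_4$ exists as long as the last side is at least $10r$. Its apex $y$ describes a curve in the upper half plane, from $y^*$ to the circle $|y|=10r$. Heron's formula gives $x\la\operatorname{Im}y\le|y-y^*|\la x$. On this curve \eqref{sat} implies
$$\frac{d}{dt}|y|^2=\frac{2|v_3'|\,\xi_1^*\operatorname{Im}y}{|y-\xi_1^*|}.$$
Hence $-x'\ge\lambda x$ for some $\lambda=N^{-C}$. Let $y_0(t)$ be the orbit which starts from $|y|=10r$, and let $v=y_0'$. Then $x\la|v|\la x$, and therefore
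\begin{equation}\label{speed}
|v(t)|\la e^{-\lambda(t-t')}|v(t')|\qquad\mbox{for }t\ge t'\ge0 .
\end{equation}

Let $\kappa\in[\lambda/4,\lambda/2]$, and let $f\in\D_\kappa$ have norm one. We solve the linearized equation with source $f$ in the form $w=\alpha v+i\beta v/|v|^2$, with $\alpha,\beta$ real. The linearized field is traceless, and $v$ solves the homogeneous equation. Therefore
$$\beta'=\operatorname{Im}(\ov vf),\qquad|\alpha'|\la\frac{|f|}{|v|}+\frac{|\beta|}{|v|^2}.$$
Choose $\beta(\infty)=0$ and $\alpha(0)=0$. By \eqref{speed}, $|\beta|\la|v|e^{-\kappa t}$, and then $|\alpha v|\la e^{-\kappa t}$. So $y_0$ is $(N^C,\kappa)$-regular.

\medskip
\noindent\underline{Step 3: the heavy bodies.} Set $h=h_s+h_w/\Lambda$ and $\mathsf x=(a,y)$. Let $a$ be within $N^{-C}$ of $a^*$, and $y$ within $1$ of the orbit $y_0$. By Step 1 and the implicit function theorem, $h_s(a,\cdot)$ has a critical point $\xi^s(a)$ near $\xi^*$. If $C_\Lambda$ is large, $h(\mathsf x,\cdot)$ has a critical point $\xi^{(0)}(\mathsf x)=\xi^s(a)+\Ot(1/\Lambda)$, with the same bound for derivatives. Consider
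\begin{equation}\label{heavy}
\mathsf x'=f(\mathsf x,\xi^{(0)}(\mathsf x)),\qquad f=\Big(\Big(i\frac{\mu_y\Lambda}{\mu_{a_l}}\nabla_{a_l}h\Big)_{l=0,1,2},\ i\nabla_yh_w\Big).
\end{equation}
Since $\mu_{a_l}\ge c\Lambda^2\mu_y$, this is a $\Ot(1/\Lambda)$ perturbation of the triangular system
$$a'=0,\qquad y'=i\nabla_yh_w(a,y,\xi^s(a)).$$
Both fields vanish at $\mathsf x^*$. By Step 2, the orbit $(a^*,y_0)$ of the triangular system is $(N^C,\kappa)$-regular. By Corollary \ref{persist}, \eqref{heavy} has a $(N^C,\kappa)$-regular orbit within $\Ot(1/\Lambda)$ of it.

We record one more consequence of Step 1. Equip $\C^7$ with the Hermitian norm given by $\sum\mu_j|z_j|^2$. At $z^*$, consider the linear field $iN^{-1}\mu^{-1}\partial^2_\xi h_s$ on the light variables. Its Hamiltonian is the sum of a positive form in $\operatorname{Re}\xi$ and a nondegenerate form in $\operatorname{Im}\xi$. Both have norm at most $1$ and inverse $\Ot(1)$. A symplectic change of basis of size $\Ot(1)$ reduces it to $\frac12\sum(p_l^2+\lambda_lq_l^2)$, with $1\la|\lambda_l|\le1$.

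The time one map of this field is therefore split, with $P^0=0$. Indeed, its multipliers of positive Krein sign lie on one half of the unit circle, at angles $\sqrt{\lambda_l}\le1$. If $C_\Lambda$ is large, the same holds for $iN^{-1}\mu^{-1}\partial_\xi^2h(\mathsf x,\xi^{(0)}(\mathsf x))$ all along the orbit, with the same five sets. We now fix $C_\Lambda$.

\medskip
\noindent\underline{Step 4: the light bodies.} Set $\eps^{-2}=\mu_y\Lambda N$. This is as large a power of $N$ as we wish if $C_0$ is large. After multiplying time by $\Lambda N$, \eqref{ode} reads
\begin{equation}\label{fast}
\dot{\mathsf x}=\eps^2f(\mathsf x,\xi),\qquad\dot\xi=g(\mathsf x,\xi):=iN^{-1}\mu^{-1}\nabla_\xi h .
\end{equation}
Since $(\partial_\xi g)^{-1}=\Ot(1)$, we can determine $\Psi=\sum_{j=0}^{100}\eps^{2j}\xi^{(j)}(\mathsf x)$ term by term so that
$$g(\mathsf x,\Psi)-\eps^2D\Psi\,f(\mathsf x,\Psi)=\Ot(\eps^{200})\qquad\mbox{in }C^1 .$$
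As $f(z^*)=0$, induction shows that $\xi^{(j)}(\mathsf x^*)=0$ for $j\ge1$. In particular the error vanishes at $\mathsf x^*$. By Corollary \ref{persist}, the field $f(\mathsf x,\Psi(\mathsf x))$ has a regular orbit within $\Ot(\eps^2)$ of that of Step 3. Let $\mathsf x(t)$ be this orbit in the time of \eqref{fast}.

We apply Lemma \ref{adiab} with rate $\eps^2\kappa$. Let $A$ be the linearization of \eqref{fast} along $(\mathsf x,\Psi(\mathsf x))$, let $B$ be that of $\eps^2f(\mathsf x,\Psi(\mathsf x))$, and let $E=(1,D\Psi)$. In the weighted norm, all entries of $A$ outside the light block are $\Ot(\eps)$, and $E=(1,0)+\Ot(\eps)$. The $j$-th time derivative of $A$ is $\Ot(\eps^{2j})$. So (a) and (b) follow from the end of Step 3. Condition (c) follows from the choice of $\Psi$, and (d) from the regularity of $\mathsf x$.

Lemma \ref{newton} now corrects $(\mathsf x,\Psi(\mathsf x))$, by at most $\eps^{100}$, to an exact orbit of \eqref{fast} whose linearization has a right inverse of norm at most $2\eps^{-51}$. Since $\eps^{-1}\le\Gamma$, this proves (ii).

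Along this orbit, $y$ stays within $o(1)$ of the curve of Step 2, and the other bodies stay within $o(1)$ of $z^*$. The moving bodies lie in $\operatorname{Re}z>r/2$. A gap which is not a contact is at least the sum of two contact gaps, up to $O(1)$, or else at least $r/2$. This gives (iii). \qed

\section{Construction of one cascade}\label{S7}

We now prove Proposition \ref{block}. Here $\la$ refers to powers of $\Gamma$, with exponents independent of $C_*$, and $\eps=\delta^{1/10}$. The constant $C_*$ is chosen large in terms of these exponents.

\subsection{The choice of $\vartheta$}
For a body $j$, built on $\phi_{n_j}$, write $\sigma^j=\sigma_{n_j}$. For the two fixed rings we remove the value $\frac1{n_j+1}$, since they only act on even functions. We require that
\begin{equation}\label{nonres}
\dist(\lambda\omega_j^0+\lambda'\omega_l^0,2\pi\Z)\ge\Gamma^{-2}\qquad\mbox{for all }j,l\mbox{ and all }\lambda\in\sigma^j,\ \lambda'\in\sigma^l .
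\end{equation}
As a function of $\vartheta$, the number $\lambda\omega_j^0+\lambda'\omega_l^0$ has slope $\lambda+\lambda'$. By Lemma \ref{spec}, $N^{-2}\le|\lambda+\lambda'|\le4$. If we ask for $2\Gamma^{-2}$ in \eqref{nonres}, we may replace by $-1$ every value within $\Gamma^{-4}$ of $-1$. This leaves $O(N^4)$ pairs $(\lambda,\lambda')$. So \eqref{nonres} holds outside $N^5$ intervals of length $1/\Gamma$.

Taking $j=l$ and $\lambda=\lambda'$ shows that every $\lambda\omega_j^0$, and in particular $\vartheta$, is at distance at least $\Gamma^{-2}/2$ from $2\pi\Z$.

\subsection{An almost invariant manifold}
Let $p=(\theta,\omega,z)\in\T^9\times\R^9\times\C^7$ range over the set where $|\omega-\omega^0|<\Gamma^{-3}$ and the bodies are separated. Let $U_0(p)=\sum u_j\in\E_{ev}$ be the sum of the sixteen bodies \eqref{body}. Set $A_j=F'(u_j)\Pi$ and $X_0=\omega\cdot\partial_\theta$, so that $X_0U_0=\sum F(u_j)$. The involution $\mathsf s(\theta,\omega,z)=(-\theta,\omega,\ov z)$ satisfies $U_0\circ\mathsf s=\mathcal SU_0$.

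We write $\OO(\eta)$ for functions of $p$ which are $\Ot(\eta)$ together with their derivatives. A \emph{polynomial} is a finite sum $\sum W_k(\omega,z)e^{-ik\cdot\theta}$ in which $\sum_jk_j=1$.

Derivatives of $u_j$ are combinations of translates of $\phi_{n_j+l}$ with $l$ bounded, so \eqref{profile} applies to them as well. Up to factors $\Ot(1)$, at distance $x$ from the core, $|u_j|$ is at most $e^{-x^2/2}$. For a ring and $x\le10d$ it is at most $e^{-(1-o(1))x^2}$. We have
$$2x^2+\tfrac12(g-x)^2\ge\tfrac25g^2,\qquad x^2+(g-x)^2\geq\tfrac12g^2,\qquad x^2+\tfrac12(g-x)^2\ge\tfrac13g^2.$$
We use the first two inequalities for a Gaussian and a ring, where $g>1.21d$. We use the third for bodies of the same type, where $g>1.4d$. This gives
\begin{equation}\label{triple}
u_ju_k\ov{u_l}\in\OO(\delta^{0.58})\quad\mbox{in $L^2$, unless }j=k=l .
\end{equation}
The neighborhoods of width $0.6d$ of the cores are disjoint. Let $\chi_j$ be their indicator functions. Using the third inequality with $g=0.6d$ and the kernel bound $\mathsf g$, we get
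\begin{equation}\label{blocks}
\|A_j-\chi_jA_j\chi_j\|+\|(1-\chi_j)u_j\|+\Big\|F'(U_0)\Pi-\sum_lA_l\Big\|\la\eps .
\end{equation}
The same bounds hold for derivatives in $p$, with $\chi_j$ held fixed.

\begin{lem}\label{manifold}
There are an even polynomial $W$ and a vector field $Y=(Y^\theta,Y^\omega,Y^z)$ independent of $\theta$, both in $\OO(\delta^{0.58})$, such that $U=U_0+W$ and $X=X_0+Y$ satisfy
\begin{equation}\label{inv}
dU\cdot X-F(U)\in\OO(\eps^{400}).
\end{equation}
Moreover $U\circ\mathsf s=\mathcal SU$, the involution $\mathsf s$ reverses $X$, and
\begin{equation}\label{red}
Y^\omega\in\OO(\delta^{1.16}),\qquad\mu_jY^z_j-i\nabla_{z_j}\sum_{l\ne j}\int|u_j|^2|u_l|^2\in\OO(\delta^{1.16}).
\end{equation}
\end{lem}

\begin{proof}
\underline{Step 1: the homological equation.} Let $f\in\OO(\eta)$ be an even polynomial of degree less than $k_0-2$. We look for $W',Y'\in\OO(\eta)$ such that
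\begin{equation}\label{homol}
\Big(X_0-\sum_jA_j\Big)W'+dU_0\cdot Y'-f\in\OO(\eps\eta).
\end{equation}
If $\sum k_j=1$, then $k\cdot\omega^0\in\vartheta+2\pi\Z$. Hence $W^0=X_0^{-1}f$ belongs to $\OO(\eta)$.

Next, for each body, we solve
$$(X_0-A_j)W^j+du_j\cdot Y_j'=f.$$
After conjugation by $e^{i\theta_j}$, the operator becomes $X_0-\omega_jR_{-z_j}\mathcal A_{n_j}R_{z_j}$, acting on Fourier modes $k$ with $\sum k_l=0$. For $k\ne0$, the number $k\cdot\omega^0$ is a nonzero multiple of $2\pi$ by \eqref{lac}. The inverse is then $\Ot(1)$, by \eqref{nonres} and Lemma \ref{spec}. For $k=0$, the component in the generalized kernel defines $Y_j'$, and the operator has an inverse $\Ot(1)$ on the complement. Since $A_j\in\OO(1)$, these inverses and projections lie in $\OO(1)$. A body and its mirror image give the same $Y'_j$, because $f$ is even.

Set $W'=W^0+\sum_j(W^j-W^0)$. The left-hand side of \eqref{homol} equals $-\sum_{l\ne j}A_l(W^j-W^0)$. Since
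$$W^j-W^0=X_0^{-1}(A_jW^j-du_j\cdot Y_j'),$$
it belongs to $\OO(\eps\eta)$ by \eqref{blocks}. If $f\circ\mathsf s=-\mathcal Sf$, we average $(W',Y')$ with its image under the reversing symmetry.

\medskip
\noindent\underline{Step 2: the iteration.} For $W=0$ and $Y=0$, the error in \eqref{inv} is $\OO(\delta^{0.58})$ by \eqref{triple}. Suppose that the error is $-f\in\OO(\eta)$, with $\eta\le\delta^{0.58}$. Adding the solution $(W',Y')$ of \eqref{homol} makes it $\OO(\eps\eta)$. Indeed, $F'(U)-\sum A_j$, $dW$ and $Y$ are all $\OO(\eps)$. After $400$ steps we reach \eqref{inv}. The degrees which occur are bounded by an absolute constant, and this fixes $k_0$.

\medskip
\noindent\underline{Step 3: the leading part of $Y$.} Expanding \eqref{inv} gives
$$dU_0\cdot Y+\big(X_0-F'(U_0)\big)W=F(U_0)-\sum_lF(u_l)+\OO(\delta^{1.16}).$$
Let $e=i\Pi(\psi u_j)$, with $\psi\in\{1,\operatorname{Re}z,\operatorname{Im}z\}$. These vectors generate the phase rotation and the magnetic translations of $u_j$, so $X_0e=A_je$. We pair the identity with $e$ using $\Omega$, and average in $\theta$.

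After an integration by parts, the term containing $W$ becomes the mean of $\Omega(W,(F'(U_0)-A_j)e)$. This is $\OO(\delta^{1.16})$ by \eqref{triple}. In the other terms, a product of bodies has nonzero mean only if its phases cancel. A product containing both a body and its mirror image is $\OO(e^{-r^2/5})$. We are left with
$$\Omega(du_j\cdot Y,e)=\Omega\big(-i\Pi(\mathsf Vu_j),e\big)+\OO(\delta^{1.16}),\qquad\mathsf V=2\sum_{l\ne j}|u_l|^2 .$$

Now $-2\Omega(w,e)$ is the variation of $\int\psi|u_j|^2$ in the direction $w$. For $w=-i\Pi(\mathsf Vu_j)$, the mass does not vary. Since $\Pi(\ov zu_j)=(\partial_z+\ov z/2)u_j$, the variation of $\int z|u_j|^2=\mu_jz_j$ is $i\int\partial_{\ov z}\mathsf V\,|u_j|^2$. This gives \eqref{red}.
\end{proof}

\subsection{The approximate solution}
Near the orbit of Proposition \ref{mech}, the pairs which are not in contact contribute $\OO(\delta^2)$ to \eqref{red}. In the time $\delta t$, the field $(Y^\omega,Y^z)$ is therefore a $\OO(\delta^{0.16})$ perturbation of the system formed by $\omega'=0$ and \eqref{ode}.

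For real $z$, reversibility gives $Y^\omega=0$ and $\operatorname{Re}Y^z=0$. By (i) of Proposition \ref{mech} and the implicit function theorem, the equations
\begin{equation}\label{equil}
\omega+Y^\theta=\omega^0,\qquad\delta^{-1}\operatorname{Im}Y^z=0
\end{equation}
have a real solution $(\omega_\infty,z_\infty)=(\omega^0,z^*)+\Ot(\delta^{0.16})$. Their Jacobian there has inverse $\Ot(1)$. Thus $p_\infty(t)=(\omega^0t,\omega_\infty,z_\infty)$ is an orbit of $X$, and $U(p_\infty(t))\in\PP^+$.

Set $\kappa_0=\delta\kappa_1$, and let $\kappa\in[\kappa_0/2,\kappa_0]$. Translate $(\omega_\infty,z_\infty)$ to $(\omega^0,z^*)$ and apply Corollary \ref{persist}. We obtain a regular orbit $(\omega(t),z(t))$, within $\Ot(\delta^{0.16})$ of that of Proposition \ref{mech}. Set
$$\theta(t)=\omega^0t-\int_t^\infty(\omega+Y^\theta-\omega^0).$$
Then $p=(\theta,\omega,z)$ is an orbit of $X$, and $|p(t)-p_\infty(t)|\la\delta^{-1}e^{-\kappa t}$. By \eqref{inv}, the function $\tilde v(t)=U(p(t))$ satisfies
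\begin{equation}\label{approx}
\|\tilde v\|_\X\la\delta^{-1},\qquad\|\partial_t\tilde v-F(\tilde v)\|_\Y\la\eps^{390}.
\end{equation}

\subsection{The linearized equation}
We apply Lemma \ref{adiab} on $\E_{ev}$, along $p$ and along $p_\infty$, with
$$A=i\vartheta+F'\big(e^{i\vartheta t}U(p)\big),\qquad B=DX(p),\qquad E=e^{i\vartheta t}dU(p).$$
Along $p_\infty$ these operators are $1$-periodic and reversible. Condition (c) is the derivative of \eqref{inv}.

\medskip
\noindent\underline{Condition (d).} We have $B=B_0+\Ot(\eps)$, where $B_0=DX_0$ satisfies $B_0^2=0$. So the propagator of $B$ is bounded on unit intervals. On $\D_\kappa$, we solve for the components $(\omega,z)$ by regularity, and then for $\theta$ by integration. The resulting right inverse is $\Ot(\delta^{-2})$.

In the periodic case $B$ is constant, and $(2\pi ik-B)^{-1}=O(1/|k|)$ for $k\ne0$. The mean of an element of $\PP^-$ has only components $(\theta,\operatorname{Im}z)$. The Jacobian of \eqref{equil} provides a preimage with components $(\omega,\operatorname{Re}z)$, of size $\Ot(\delta^{-1})$.

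\medskip
\noindent\underline{Conditions (a) and (b).} On $[n,n+1]$, $U(p(t))$ is within $\Ot(\eps)$ of a sum of bodies $u_j(t)$ with frequencies $\omega_j^0$ and fixed centers, each of which solves \eqref{LLL}. Extend $F'$ by zero on $\E^\perp$, and work on the even functions of $L^2(\C)$.

For one body, the time one map on $\E$ is unitarily equivalent to $e^{\omega_j^0\mathcal A_{n_j}}$, because $e^{i\omega_j^0}=e^{i\vartheta}$. On $\E^\perp$ it is multiplication by $e^{i\vartheta}$, which corresponds to $\lambda=-1$. The propagator is $\Ot(1)$ on unit intervals. Indeed, Gaussians have no hyperbolic eigenvalues, and the frequencies of the rings are bounded by an absolute constant. Set
$$\Sigma_+=\bigcup_j\big\{e^{-i\lambda\omega_j^0}:\lambda\in\sigma^j\big\},$$
and let $\Sigma_s,\Sigma_u$ consist of the hyperbolic multipliers of the rings. By \eqref{nonres} and Lemma \ref{spec}, each of these time one maps is split, with $\gamma=\Gamma^{-2}/10$. For a moving body this holds on $L^2(\C)$, and for a fixed ring it holds on even functions.

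By \eqref{blocks}, it remains true when $A_j$ is replaced by $\chi_jA_j\chi_j$. These operators act on mutually orthogonal subspaces, and on even functions a body and its mirror image form a single block. So the time one map associated with $\sum\chi_jA_j\chi_j$ is split. By \eqref{blocks} and Duhamel's formula, the propagator of $A$ is $\Ot(1)$ on $[n,n+1]$, and $L_n$ is split. We may then restrict to $\E_{ev}$.

The same comparison shows that $P_n^0$ is within $\Ot(\eps)$ of the sum of the projections onto the generalized kernels of the bodies. These kernels are the tangent spaces, so (b) holds.

Finally, $A(t)$ is a $1$-periodic function of $t$ and a smooth function of the slow variable $(\theta-\omega^0t,\omega,z)$. The first derivative of this variable is $\Ot(\delta^{0.16})$, and its $j$-th derivative is $\Ot(\delta^{j-1})$ for $j\ge2$. Duhamel's formula then gives $\|\Delta^jL_n\|\la\eps^j$.

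\subsection{End of the proof of Proposition \ref{block}}
Lemma \ref{adiab} gives right inverses of $\LL_{\tilde v^\per}$ on $\PP^-$ and of $\LL_{\tilde v}$ on $\D_\kappa$, of norm at most $\eps^{-51}$. We solve first for the periodic part $w^\per$. We then remove the error $(F'(\tilde v)-F'(\tilde v^\per))w^\per\in\D_\kappa$. By \eqref{approx}, this gives a right inverse of $\LL_{\tilde v}$ on $\Y$ of norm at most $\eps^{-113}$. Lemma \ref{newton} provides a solution $v$ with $\|v-\tilde v\|_\X\le\eps^{200}$. It satisfies (i) if $C_0$ is large in terms of $C_*$, and
\begin{equation}\label{close}
\|v(t)-U_0(p(t))\|\la\delta^{0.58}\qquad\mbox{for all }t\ge0 .
\end{equation}

Outside $Z$, the bodies are $\Ot(e^{-r^2/10})$. Hence $|v|^2\la\delta^{1.16}$ there, while $K_0\la\delta^{-1}$. Lemma \ref{local} gives (ii).

At $t=0$, the satellite and the anchors have masses at most $mN^{C_0}$ and centers in $|z|\le12r$. The other bodies have masses $O(N)$ and cores in $|z|\le3N$. We use \eqref{close} on $|z|\le5N$, and (ii) elsewhere. This gives (iii).

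For $t\ge\Gamma^{C_0}$, the satellite is within $1$ of $y^*=2N+O(r)$. Its mass is $2\pi\omega_y\ge36m$. On $N\le|z|\le5N$, the bodies other than the satellite and its mirror image have total mass $O(N)$. So \eqref{close} gives (iv). \qed

\end{document}
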